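\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\def\NN{\mathbb N}
\def\PP{\mathbb P}
\def\Not{\medskip\noindent{\bf Notation: }}
\def\Obs{\medskip\noindent{\bf Remark: }}
\def\Ex{\medskip\noindent{\bf Example: }}

\title{Equations of polynomial degree for secant varieties of Segre-Veronese varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small\begin{quote} ABSTRACT. Consider partially symmetric tensors of fixed order $d\geq 3$ whose sides have comparable lengths. We prove that, for every $r$ up to $(1-\varepsilon)$ times the expected generic rank, the $r$-th secant variety of the Segre-Veronese variety is a generically reduced irreducible component of the scheme defined by its equations of degree $O(r^{d/(d-1)})$. For large formats, its prime ideal is the saturation of an ideal generated in polynomial degree, and the summands of a general tensor of rank $r$ are given by a formula of polynomial degree. The proofs rest on a rigidity theorem for ``tangential systems'', by which any single equation of a somewhat higher secant variety produces all the local equations.
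\end{quote}}

\section{Introduction}

This paper concerns the degree of the equations needed to recognize a general tensor of given rank.

The $2$-minors of a hypermatrix generate the ideal of a Segre variety (\cite{Ha}) and, more generally, of a Segre-Veronese variety (\cite{Be}). These are the equations of the tensors of rank one. Tensor decomposition and its applications call for the equations of the secant variety $\sigma_r$, the closure of the set of sums of $r$ decomposable tensors. For tensors of order $d$ with sides of length about $n$, the ambient space has dimension $N\asymp n^d$ and the cone of decomposable tensors has dimension $m\asymp n$. So the problem arises for all $r<N/m\asymp n^{d-1}$.

For $r=2$ the ideal is generated by $3$-minors (\cite{Ra}). For large $r$ one usually looks for equations that define $\sigma_r$ as an irreducible component. For the $d$-uple embedding of $\PP^n$ they were found in \cite{IK} and \cite{LO}, as minors of catalecticants and of Young flattenings, when $r\leq\binom{n+\lfloor (d-1)/2\rfloor}{n}$. Rank conditions on matrices of linear forms cannot go beyond $r=O(n^{\lfloor d/2\rfloor})$ (see \cite{BR}, \cite{Ga}, \cite{EGOW}, \cite{Bu}). The nonlinear flattenings of \cite{DM} distinguish secant varieties from cactus varieties, at ranks of the same order of magnitude. For larger ranks, a dimension count in \cite{KV} gives one nonzero equation of degree at most $n^{2d}$ in the Segre case, if $r\leq n^{d-1}/100d$. That count does not show that the equations of low degree define $\sigma_r$, even near its general point. To our knowledge, the only general bound available for this purpose was the degree of $\sigma_r$, with its exponential estimate $d^{rm}$.

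Here we obtain a polynomial bound in almost the whole range. Fix $d\geq3$ and $0<\varepsilon<1$, and suppose that the ratio of any two sides is at least $\varepsilon$. Theorem \ref{main} says that
\begin{center}
\emph{for every $r\leq(1-\varepsilon)N/m$, the equations of $\sigma_r$ of degree $O(r^{d/(d-1)})$\\ generate its ideal at the generic point.}
\end{center}
The constant depends only on $d$ and $\varepsilon$. Since $\sigma_r$ has no equation of degree at most $r$ (\cite{LM}), the exponent is within $1/(d-1)$ of the best possible. Theorem \ref{explicit} gives an explicit bound which, for sides of comparable lengths, applies to all but $O(m)$ of the values $r<N/m$.

We then separate $\sigma_r$ from the other components. Theorem \ref{formula} extends Sylvester's procedure for binary forms: the summands of a general tensor of rank $r$ are obtained from the roots of a polynomial in one variable, and all the coefficients involved are rational functions of the tensor, of polynomial degree. It follows (Theorem \ref{ideal}) that $I(\sigma_r)=\mathfrak a:\Delta^\infty$, where $\Delta$ and the generators of $\mathfrak a$ have degree polynomial in $N$. Section \ref{other} treats Grassmannians and products of many lines.

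The method is as follows. The differentials of the equations of bounded degree attach a linear space to each set of general decomposable tensors. This space contains their tangent spaces and grows with the set. We call such a family a ``tangential system'' (Definition \ref{system}). We show that once it exceeds the span of the tangent spaces it must quickly fill the ambient space (Theorem \ref{rigid}). A single equation of a higher secant variety prevents this (Theorem \ref{one}), and a dimension count provides such an equation.

Lemma \ref{count} is the standard count used in \cite{KV}. Lemma \ref{station} adapts the stationarity argument of \cite{Ad}, \cite{Ne} and \cite{BC}. Non-defectivity and identifiability in our range, which we recover along the way, are known from \cite{BC} and \cite{MM}. Our setting of infinitely many generic points is that of the semilinear representations studied in \cite{Ro} and \cite{NS}.

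Our equations arise as the kernel of an explicit linear map; we do not have closed expressions for them. We also make no claim that they generate $I(\sigma_r)$ before saturation.

\section{Preliminaries}

We work over an algebraically closed field $K$ of characteristic zero. Given vector spaces $V_1,\ldots,V_t$ of dimensions $n_i\geq2$ and integers $d_i\geq1$ with $d=d_1+\cdots+d_t\geq 3$, put
$$V=S^{d_1}V_1\otimes\cdots\otimes S^{d_t}V_t,\qquad X=\{v_1^{d_1}\otimes\cdots\otimes v_t^{d_t}\mid 0\neq v_i\in V_i\}.$$
Thus $X$ is the cone over the Segre-Veronese variety, without its vertex. We set
$$N=\dim V,\qquad m=\dim X=1+\sum_i(n_i-1).$$
The reductive group $G=\prod GL(V_i)$ acts irreducibly on $V$ and transitively on $X$. The secant variety $\sigma_r\subset V$ is the closure of the set of sums of $r$ points of $X$, and $\sigma_0=\{0\}$.

\Not For $x=v_1^{d_1}\otimes\cdots\otimes v_t^{d_t}$ and $w\in V_i$, we write $x[w]$ for the product obtained by replacing one factor $v_i$ by $w$. The map $w\mapsto x[w]$ is injective on each $V_i$, and the tangent space to $X$ at $x$ is $T_x=\sum_i x[V_i]$.

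\medskip
We use two known results. By Terracini's Lemma, the tangent space to $\sigma_r$ at a sum of $r$ general points of $X$ is the sum of their tangent spaces. By \cite{Be}, the ideal of $\overline X$ is generated by quadrics, namely the $2$-minors of the generic partially symmetric hypermatrix.

\begin{defi} A subset of $I(\sigma_r)$ ``defines $\sigma_r$ generically'' if it generates $I(\sigma_r)$ in the local ring of $V$ at the generic point of $\sigma_r$. We say that $\sigma_r$ is ``generically defined in degree $D$'' if its equations of degree at most $D$ have this property.
\end{defi}

Equivalently, $\sigma_r$ is a generically reduced irreducible component of the scheme defined by those equations. This holds if and only if their differentials cut out the tangent space to $\sigma_r$ at a general point.

\begin{lemma}\label{gap} Let $\delta$ be the least of the numbers $(n_i-1)(n_j-1)$, for $i<j$, and $\binom{n_i}{2}$, for $d_i\geq2$. If a subspace $F\subset V$ is invariant under the stabilizer of $x\in X$ and contains $T_x$ strictly, then $\dim F\geq m+\delta$.
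\end{lemma}

\begin{proof} Write $V_i=Kv_i\oplus W_i$. Then $V$ is the direct sum of the spaces
$$V_\alpha=\bigotimes_i v_i^{d_i-\alpha_i}S^{\alpha_i}W_i,\qquad 0\leq\alpha_i\leq d_i,$$
and $T_x$ is the sum of those with $|\alpha|\leq1$. The $V_\alpha$ are pairwise non-isomorphic irreducible modules for $\prod GL(W_i)$, so $F$ is a sum of some of them. A nonzero map $W_i\to Kv_i$ belongs to the Lie algebra of the stabilizer. If $\alpha_i>0$, it sends $V_\alpha$ nontrivially into the summand where $\alpha_i$ is lowered by one. Hence $F$ contains some $V_\alpha$ with $|\alpha|=2$, and this has dimension at least $\delta$.
\end{proof}

\begin{lemma}\label{count} If $0<Rm<N$, then $I(\sigma_R)$ contains a nonzero form of degree at most $N\,d^{Rm/(N-Rm)}$.
\end{lemma}

\begin{proof} The map $(z,w_1,\ldots,w_t)\mapsto\bigotimes_i(zv_i+w_i)^{d_i}$, with $z\in K$ and $w_i\in W_i$, has dense image in $\overline X$. So $\sigma_R$ is parameterized by forms of degree $d$ in $a=Rm$ variables. Substitution sends the forms of degree $D$ on $V$ to a space of dimension
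$$\prod_{i=1}^{a-1}\Big(1+\frac{dD}{i}\Big)\leq d^{a-1}\prod_{i=1}^{a-1}\Big(1+\frac Di\Big).$$
The source has dimension
$$\prod_{i=1}^{N-1}\Big(1+\frac Di\Big)\geq\Big(1+\frac DN\Big)^{N-a}\prod_{i=1}^{a-1}\Big(1+\frac Di\Big).$$
For $D=\lfloor Nd^{a/(N-a)}\rfloor$ the source is larger, so the kernel is nonzero.
\end{proof}

\section{Tangential systems}\label{systems}

\subsection{Definitions and Remarks}

For a finite set $B\subset\NN$, let $L_B$ be the function field of $X^B$, and let $L$ be the union of these fields. Each $s\in\NN$ gives a generic point $x_s\in X(L)$, with tangent space $T_s\subset V_L=V\otimes_KL$. We put
$$x_B=\sum_{s\in B}x_s,\qquad T_B=\sum_{s\in B}T_s.$$
We write $By$ for $B\cup\{y\}$; the notation $Byz$ always means that $y,z$ are distinct and not in $B$.

A subspace of $V_L$ is \emph{defined over $B$} if it has a basis in $V\otimes L_B$. It is then the same as a rational map from $X^B$ to a Grassmannian. The permutations of $\NN$ act on $L$, and $G$ acts on both $V$ and $L$. These actions commute, and a subspace is $G$-stable when the corresponding rational map is equivariant.

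\Obs A subspace defined over $A$ and over $B$ is defined over $A\cap B$, because the entries of its reduced echelon basis lie in $L_A\cap L_B=L_{A\cap B}$. Consequently a subspace is defined over $B$ if and only if it is fixed by all permutations that fix $B$ pointwise.

\begin{defi}\label{system} A ``tangential system of length $R$'' is a family of proper subspaces $E_B\subsetneq V_L$, indexed by the sets $B\subset\NN$ with $|B|\leq R$, such that:
\begin{enumerate}
\item $E_B$ is $G$-stable and defined over $B$;
\item $\tau E_B=E_{\tau B}$ for every permutation $\tau$ of $\NN$;
\item $T_B\subset E_B\subset E_C$ whenever $B\subset C$.
\end{enumerate}
Its ``increments'' are the numbers $g(j)=\dim E_{By}/E_B$, where $|B|=j<R$.
\end{defi}

\Ex If $\sigma_R\neq V$, the spaces $T_B$ form a tangential system of length $R$.

\Ex Take an equivariant family of subspaces $F_x\supsetneq T_x$, and equivariant linear maps $\varphi_x$ from $F_x/T_x$ to a fixed $G$-module. The sums $\sum_{s\in B}u_s$ with $u_s\in F_{x_s}$ and $\sum\varphi_{x_s}(u_s)=0$ form a tangential system, as long as they do not fill $V_L$. Such a system can agree with $T_B$ for small sets and differ from it for larger ones.

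\begin{lemma}\label{satur} Every tangential system is contained in one of the same length which is ``saturated'', in the following sense: $E_\emptyset=0$ and, for $|B|\leq j\leq R$ and $s\notin B$,
\begin{equation}\label{sat}
E_B=\bigcap\{E_C\mid C\supset B,\ |C|=j,\ s\notin C\}.
\end{equation}
\end{lemma}

\begin{proof} Replace $E_B$ by the intersection of the $E_C$ with $C\supset B$ and $|C|=R$. By the Remark it is defined over $B$, and the other conditions of Definition \ref{system} are clear. The new $E_\emptyset$ comes from a proper $G$-submodule of $V$, so it is zero. By construction, the new $E_B$ is the intersection of all the new $E_C$ with $C\supset B$ and $|C|=j$. Finitely many such $C$ suffice, and a permutation fixing $B$ pointwise moves all of them away from $s$.
\end{proof}

\begin{lemma}\label{station} Let $E$ be a saturated system of length $R$. Let $B\subset C$ and $s\notin C$, and let $U\subset V_L$ be defined over $Bs$. Put $\rho=\dim U/(U\cap E_C)$. If $|C|+\rho<R$, then $U\cap E_C\subset E_B$.
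\end{lemma}

\begin{proof} Choose sets $C=C_0\subset\cdots\subset C_{\rho+1}$ not containing $s$, with $|C_i|=|C|+i$. The spaces $U\cap E_{C_i}$ increase and have codimension at most $\rho$ in $U$. So $U\cap E_{C_i}=U\cap E_{C_{i+1}}$ for some $i$. Call this space $U'$, and put $C'=C_{i+1}$.

The permutations of $C'\setminus B$ fix both $U$ and $E_{C'}$. Hence $U'=U\cap E_{C'\setminus\{y\}}$ for every $y\in C'\setminus B$. By the Remark, $U'$ is defined over $Bs$. Applying the permutations that fix $Bs$ pointwise, we find $U'\subset E_{C''}$ for every $C''\supset B$ with $|C''|=|C'|$ and $s\notin C''$. By (\ref{sat}), $U'\subset E_B$.
\end{proof}

\begin{corol}\label{convex} Let $E$ be a saturated system of length $R$.
\begin{enumerate}
\item If $|C|+m<R$ and $s\notin C$, then $T_s\cap E_C=0$. Hence $g(j)\geq m$ for $j<R-m$, and $\dim T_C=m|C|$ for $|C|\leq R-m$.
\item If $j+g(j)<R$, then $E_{Bs}\cap E_C=E_B$ whenever $B\subset C$, $|C|\leq j$ and $s\notin C$. Hence $g(0)\leq g(1)\leq\cdots\leq g(j)$.
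\end{enumerate}
\end{corol}

\begin{proof} For 1, apply Lemma \ref{station} with $B=\emptyset$ and $U=T_s$. For 2, we may enlarge $C$ so that $|C|=j$. Take $U=E_{Bs}$. Then $U/(U\cap E_C)$ embeds in $E_{Cs}/E_C$, so $\rho\leq g(j)$ and the lemma applies. In particular, for $|B|<j$ the space $E_{Bs}/E_B$ embeds in $E_{Bys}/E_{By}$.
\end{proof}

\subsection{Two equal increments}

We now show that two equal consecutive increments force a system to lie in a sum of spaces that each depend on one point only. Fix $b\geq1$ and consider the conditions
\begin{align}
E_{By}\cap E_{Bz}&=E_B &&\text{for } |B|=b \text{ and } |B|=b+1,\label{I}\\
E_{By}+E_{Bz}&=E_{Byz} &&\text{for } |B|=b.\label{S}
\end{align}
The first step is linear algebra.

\begin{lemma}\label{glue} Let $W$ be a vector space over any field. Let $E_B\subset W$ be subspaces indexed by the subsets $B$ of a countable set with $b\leq|B|\leq b+2$, increasing with $B$ and satisfying (\ref{I}) and (\ref{S}). For a set $J$ of indices, let $\Gamma(J)$ be the space of families
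$$u_B\in W/E_B,\qquad B\subset J,\quad |B|=b,$$
such that, for each $C\subset J$ with $|C|=b+1$, the $u_B$ with $B\subset C$ have the same image in $W/E_C$.

If $J\subset J'$ and $|J|\geq b+1$, the restriction $\Gamma(J')\to\Gamma(J)$ is bijective. Moreover, if $s\in J$ and $u\in\Gamma(J)$ has $u_B=0$ for all $B\ni s$, then its extension has the same property.
\end{lemma}

\begin{proof} It is enough to treat $J'=Jz$. Let $u\in\Gamma(J)$, and let $A\subset J$ with $|A|=b-1$. Choose distinct $y,y'\in J\setminus A$. The classes $u_{Ay}$ and $u_{Ay'}$ agree modulo
$$E_{Azyy'}=E_{Azy}+E_{Azy'}.$$
Since $E_{Azy}\cap E_{Azy'}=E_{Az}$, there is exactly one $u_{Az}\in W/E_{Az}$ which agrees with $u_{Ay}$ modulo $E_{Azy}$ and with $u_{Ay'}$ modulo $E_{Azy'}$. For any third $y''\in J\setminus A$, the classes $u_{Az}$ and $u_{Ay''}$ then agree modulo
$$E_{Azy''y}\cap E_{Azy''y'}=E_{Azy''}.$$
So these $u_{Az}$ give the unique extension of $u$. Under the last hypothesis, if $s\in A$ then $u_{Ay}=u_{Ay'}=0$, and therefore $u_{Az}=0$.
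\end{proof}

\begin{propos}\label{split} Let $E$ be a tangential system of length at least $b+2$ satisfying (\ref{I}) and (\ref{S}). For each $s\in\NN$ there is a $G$-stable subspace $F_s\supset T_s$, defined over $\{s\}$ and of dimension at most $g(b)$, such that
$$E_C\subset\sum_{s\in C}F_s\qquad\text{for } |C|=b+1.$$
In particular, if $g(b)<m+\delta$, then $E_C=T_C$ for $|C|=b+1$.
\end{propos}

\begin{proof} Apply Lemma \ref{glue} with $W=V_L$. Let $\widetilde V\subset\Gamma(\NN)$ be the $K$-vector space of families in which every $u_B$ has a representative in $V\otimes L_B$.

\smallskip
\emph{Step 1: $\widetilde V$ is finite dimensional and $\Gamma(\NN)=\widetilde V\otimes L$.}
The spaces $E_B$ with $b\leq|B|\leq b+2$ are given by symmetric rational maps from $X^{|B|}$ to Grassmannians. On a dense open subset $\mathcal U\subset X^{b+3}$, these maps are regular at all subtuples, their values increase with the subtuple, and (\ref{I}) and (\ref{S}) hold.

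Take a set $Z$ of $b+1$ new indices and general points $x_z\in X(K)$, $z\in Z$. Any $b+3$ distinct indices in $\NN\cup Z$ give an $L$-point of $\mathcal U$. Indeed, the coordinates indexed by $Z$ lie in the corresponding projection of $\mathcal U$, and the others are generic. So the family $E_B$, for $b\leq|B|\leq b+2$, extends to $\NN\cup Z$, with $E_B$ defined over $B\cap\NN$. Lemma \ref{glue} gives
$$\Gamma(Z)\cong\Gamma(\NN\cup Z)\cong\Gamma(\NN).$$
The space $\Gamma(Z)$ has a finite basis defined over $K$. Let $u^1,\ldots,u^k$ be the corresponding basis of $\Gamma(\NN)$. Applying the lemma over the field $L_B$ to $Z\subset Z\cup B$, we see that $u^i_B$ has a representative in $V\otimes L_B$. Thus $u^i\in\widetilde V$.

Conversely, let $u=\sum a_iu^i\in\widetilde V$ with $a_i\in L$. Restriction to $\Gamma(C)$ shows that $a_i\in L_C$ for every $C\subset\NN$ with $|C|=b+1$. Taking two disjoint such sets, we get $a_i\in K$.

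\smallskip
\emph{Step 2: a projection onto $V$.}
The group $G$ acts on $\Gamma(\NN)$ componentwise, and it preserves $\widetilde V$. For $|C|=b+1$, restriction to $C$ identifies $\widetilde V$ with a finite dimensional space of rational sections of $\bigoplus_{B\subset C}V/E_B$. This is a $G$-linearized vector bundle on an open subset of $X^C$. The largest open set where all these sections are regular is $G$-stable. Hence $\widetilde V$ is a rational $G$-module.

The map $\iota:V_L\to\Gamma(\NN)$, $v\mapsto(v\bmod E_B)_B$, restricts to a $G$-map $V\to\widetilde V$. This is nonzero because $E_B\neq V_L$, so it is injective. As $G$ is reductive, there is a $G$-map $\pi:\widetilde V\to V$ with $\pi\iota=\mathrm{id}$. We extend $\pi$ linearly over $L$.

\smallskip
\emph{Step 3: the spaces $F_s$.}
Put
$$\widetilde F_s=\{u\in\Gamma(\NN)\mid u_B=0\text{ for all }B\ni s\}.$$
This space is $G$-stable and contains $\iota(T_s)$. Let $s\in C$ and $|C|=b+1$. By the last assertion of Lemma \ref{glue}, it suffices to impose $u_B=0$ for $s\in B\subset C$. So the subspace $\widetilde F_s$ of $\widetilde V\otimes L$ is defined over every such $C$, and hence over $\{s\}$.

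Inside $\Gamma(C)$, the space $\widetilde F_s$ consists of the families whose component at $C\setminus\{s\}$ lies in $E_C/E_{C\setminus\{s\}}$ and whose other components vanish. Therefore $\dim\widetilde F_s=g(b)$ and $\iota(E_C)\subset\sum_{s\in C}\widetilde F_s$. The spaces $F_s=\pi(\widetilde F_s)$ have the required properties.

Finally, $F_s$ is an equivariant rational map from $X$ to a Grassmannian. By transitivity it is regular, and its value at $x$ is invariant under the stabilizer of $x$. If $g(b)<m+\delta$, Lemma \ref{gap} gives $F_s=T_s$.
\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{rigid} Let $r\geq1$ and $c=N-rm>0$. Suppose that, for some integer $h$ with $1\leq h\leq\delta$,
\begin{equation}\label{length}
R\geq r+m+2h+\frac{c}{m+h}.
\end{equation}
Then every tangential system of length $R$ satisfies $E_B=T_B$ and $\dim T_B=rm$ for $|B|=r$.
\end{theorem}

\begin{proof} By Lemma \ref{satur} we may assume that $E$ is saturated. Consider the integers $j$ with
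$$r+h+1\leq j\leq R-m-h.$$
By (\ref{length}) there are at least $c/(m+h)$ of them. Suppose that $g(j)\geq m+h$ for all of them. The first $r$ increments are at least $m$ by Corollary \ref{convex}, so the sum of all the increments is at least $rm+c=N$. This is impossible, since the spaces $E_B$ are proper.

So $g(j)<m+h$ for one such $j$. Then $j+g(j)<R$, and Corollary \ref{convex} gives
$$m\leq g(r)\leq g(r+1)\leq\cdots\leq g(r+h)\leq g(j)<m+h.$$
Hence $g(b)=g(b+1)<m+\delta$ for some $b$ with $r\leq b<r+h$. Since $b+2\leq j$, the same corollary gives (\ref{I}). Then (\ref{S}) follows from $g(b)=g(b+1)$ by comparing dimensions.

By Proposition \ref{split}, $E_C=T_C$ for $|C|=b+1$. Thus the increments $g(0),\ldots,g(b)$, each at least $m$, are all equal to $m$. For $|B|=r$ we conclude that $\dim E_B=rm=\dim T_B$.
\end{proof}

\section{Equations of secant varieties}

\subsection{From one equation to all the local equations}

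\begin{theorem}\label{one} Let $r$ and $R$ be as in Theorem \ref{rigid}, and let $f$ be any nonzero element of $I(\sigma_R)$. Let $M$ be the span of the $G$-translates of $f$ and of their partial derivatives of all orders. Then $\dim\sigma_r=rm$, and $M\cap I(\sigma_r)$ defines $\sigma_r$ generically.
\end{theorem}

\begin{proof} The space $M$ is stable under $G$ and under differentiation. By Taylor's formula it is also stable under the translations of $V$. For $|B|\leq R$ put
$$E_B=\{v\in V_L\mid dp(x_B)(v)=0\text{ for all }p\in M\cap I(\sigma_{|B|})\}.$$
We claim that this is a tangential system. Conditions 1 and 2 of Definition \ref{system} and the inclusion $T_B\subset E_B$ are immediate.

Let $B\subset C$, $p\in M\cap I(\sigma_{|C|})$ and $v\in E_B\cap(V\otimes L_B)$. For every $K$-point $w$ of $\sigma_{|C|-|B|}$, the polynomial $p(\,\cdot+w)$ lies in $M\cap I(\sigma_{|B|})$. So $dp(x_B+w)(v)=0$. This identity is polynomial in $w$, hence it also holds at the generic point $w=x_{C\setminus B}$. Therefore $E_B\subset E_C$.

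Now let $p$ be a nonzero element of least degree in $M\cap I(\sigma_R)$. One of its first derivatives is nonzero. That derivative lies in $M$ and has lower degree, so it does not vanish on $\sigma_R$. Hence $E_B\neq V_L$ for $|B|=R$, and so for all $B$.

By Theorem \ref{rigid}, for $|B|=r$ the differentials of $M\cap I(\sigma_r)$ at $x_B$ cut out exactly $T_B$, which is the tangent space to $\sigma_r$ and has dimension $rm$.
\end{proof}

\begin{theorem}\label{explicit} Let $r\geq 1$, $c=N-rm$ and $\eta=\min\{1,\delta/m\}$. If $\eta c\geq16m^2$, then $\sigma_r$ has codimension $c$ and is generically defined in degree
$$D=N\,d^{\,4N/(\eta c)}.$$
\end{theorem}

\begin{proof} Take $h=\eta m=\min\{\delta,m\}$ and $R=\lceil r+3m+c/(m+h)\rceil$. Then (\ref{length}) holds, and
$$N-Rm\geq\frac{hc}{m+h}-3m^2-m\geq\frac{\eta c}{2}-4m^2\geq\frac{\eta c}{4}.$$
By Lemma \ref{count}, $\sigma_R$ has a nonzero equation of degree at most $D$. Apply Theorem \ref{one} to it.
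\end{proof}

\Obs We have $\eta=1$ as soon as $n_i-1\geq\sqrt{2m}$ for all $i$. The theorem then covers every $r\leq N/m-16m$.

\subsection{A bound in terms of the rank}

When $r$ is much smaller than $N/m$, we get a better bound by pulling back equations from a smaller format.

\begin{lemma}\label{inherit} Let $X'$ be obtained from $X$ by lowering one dimension $n_i\geq3$ by one.
\begin{enumerate}
\item If $r$ general tangent spaces of $X'$ are independent, the same holds for $X$.
\item Suppose that $n_i\geq4$, and let $X''$ be obtained by lowering $n_i$ by two. If $r$ general tangent spaces of $X''$ are independent and $\sigma_r(X')$ is generically defined in degree $D$, then $\sigma_r(X)$ is generically defined in degree $D$.
\end{enumerate}
\end{lemma}

\begin{proof} Choose general vectors $p_0,\ldots,p_{d_i}\in V_i$, and then general $K$-points $x_1,\ldots,x_r$ of $X$. Let $\pi_a$ and $\pi_{ab}$ be the linear maps on $V$ induced by $V_i\to V_i/\langle p_a\rangle$ and $V_i\to V_i/\langle p_a,p_b\rangle$. They send the $x_s$ to general points of $X'$ and $X''$, and they send tangent spaces onto tangent spaces. By counting dimensions, their kernels on $T_{x_s}$ are $\langle x_s[p_a]\rangle$ and $\langle x_s[p_a],x_s[p_b]\rangle$.

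1. If $\sum u_s=0$ with $u_s\in T_{x_s}$, then $\pi_0(u_s)=\pi_1(u_s)=0$ for all $s$. So $u_s=0$.

2. Let $v\in V$ be killed by the differentials at $\sum x_s$ of all the equations of degree at most $D$. These include the pullbacks by $\pi_a$ of the equations of $\sigma_r(X')$ of degree at most $D$. Hence for each $a$ there are $u_{a,s}\in T_{x_s}$ with
$$\pi_a(v)=\sum_s\pi_a(u_{a,s}).$$
Independence for $X''$ gives $\pi_{ab}(u_{a,s}-u_{b,s})=0$. So, for fixed $s$, the affine lines $u_{a,s}+Kx_s[p_a]$ meet pairwise. Any three of their directions are independent, so no three of them are coplanar. Therefore they all pass through one point $u_s\in T_{x_s}$.

Now $v-\sum u_s$ is killed by every $\pi_a$. As a polynomial in $V_i$ of degree $d_i$, it is divisible by $p_0\cdots p_{d_i}$, so it is zero. Thus $v$ is tangent to $\sigma_r(X)$.
\end{proof}

\begin{theorem}\label{main} For every $d\geq3$ and $0<\varepsilon<1$ there is a constant $\kappa$ with the following property. Let $X$ be a Segre-Veronese cone of order $d$ with $\min n_i\geq\varepsilon\max n_i$. If
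$$1\leq r\leq(1-\varepsilon)\frac Nm,$$
then $\sigma_r$ is generically defined in degree $\kappa\,r^{d/(d-1)}$.
\end{theorem}

\begin{proof} There are finitely many choices of $(d_1,\ldots,d_t)$, so we fix one. With $n=\min n_i$ we have
$$n^d/d!\leq N\leq(n/\varepsilon)^d,\qquad m\leq dn/\varepsilon,\qquad \delta\geq\binom n2 .$$
Since $d\geq3$, there is $n_*=n_*(d,\varepsilon)\geq2$ such that $n\geq n_*$ implies $\eta=1$ and $\varepsilon N\geq16m^2$. As $c\geq\varepsilon N$, Theorem \ref{explicit} gives:
\begin{equation}\label{large}
\text{if } n\geq n_*,\text{ then }\dim\sigma_r=rm\text{ and }\sigma_r\text{ is generically defined in degree } d^{4/\varepsilon}N.
\end{equation}
The finitely many pairs $(X,r)$ with $n<n_*$ are absorbed in $\kappa$.

Let $\nu$ be the least integer greater than $n_*$ such that
$$r\leq(1-\varepsilon)\frac{(\nu-1)^{d-1}}{d\cdot d!}.$$
Then $\nu^d=O(r^{d/(d-1)})$. If $n_*\leq n\leq\nu$, the result follows from (\ref{large}).

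Suppose that $n>\nu$. By the choice of $\nu$, (\ref{large}) applies to the format with all dimensions $\nu-1$ and to the format with all dimensions $\nu$. The first, together with part 1 of Lemma \ref{inherit}, shows that $r$ general tangent spaces are independent whenever all the dimensions are at least $\nu-1$. In the second, $\sigma_r$ is generically defined in degree $d^{4/\varepsilon}\nu^d$. By part 2 of Lemma \ref{inherit}, this bound persists as we raise the dimensions, one step at a time, to $n_1,\ldots,n_t$.
\end{proof}

\section{Decomposition of a general tensor and the ideal of $\sigma_r$}

In this section $r$ and $D$ are as in Theorem \ref{explicit}, and $B=\{1,\ldots,r\}$. We return to the generic points $x_s\in X(L)$. Thus $x_B$ is the generic point of $\sigma_r$, and $T_B=T_1\oplus\cdots\oplus T_r$. All the exponents $O(1)$ are absolute constants. For large formats as in Theorem \ref{main} we have $D=O(N)$, so the bounds below are polynomial in $N$.

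\Not $\mathcal D_s$ is the set of $K$-derivations of $L_{\{s\}}$, extended to $L$ so as to kill $L_{\{y\}}$ for $y\neq s$. The vectors $\partial x_s$, for $\partial\in\mathcal D_s$, span $T_s$. For $u\in T_s$, the class of $\partial u$ modulo $T_s$ is $L$-linear in $u$.

\begin{lemma}\label{second} Let $s\in B$ and $u\in T_s$. Then $\partial u\in T_B$ for all $\partial\in\mathcal D_s$ if and only if $u\in Lx_s$.
\end{lemma}

\begin{proof} Multiples of $x_s$ clearly have this property. For the converse, take $R\geq r+3m$ as in the proof of Theorem \ref{explicit}. Since $\sigma_R\neq V$, Lemma \ref{satur} gives a saturated system $E$ of length $R$. For $s\notin C$ put
$$Q_C=\{w\in T_s\mid \partial w\in T_s+E_C\text{ for all }\partial\in\mathcal D_s\}.$$
These spaces increase with $C$, are defined over $Cs$, and are compatible with the permutations fixing $s$. By hypothesis $u\in Q_{B\setminus\{s\}}$.

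Add indices to $B\setminus\{s\}$ one at a time. Within $m$ steps we reach a set $C$ at which $Q_C$ does not grow. By symmetry $Q_C=Q_{C\setminus\{y\}}$ for all $y\in C$, so $Q_C$ is defined over $\{s\}$. Then the span $U$ of $T_s$ and of all the $\partial Q_C$ is also defined over $\{s\}$. Since $U\subset T_s+E_C$, we have $\dim U/(U\cap E_C)\leq m$. As $|C|+m<R$, Lemma \ref{station} gives $U\cap E_C=0$. Hence $U=T_s$.

So $u$ lies in the kernel of the second fundamental form of $X$ at $x_s$. In the notation of Lemma \ref{gap}, this form is given, up to nonzero constants, by the products $W_i\times W_j\to W_i\otimes W_j$ for $i\neq j$, and $W_i\times W_i\to S^2W_i$ for $d_i\geq2$. Each $W_i$ occurs in one of them, because $d\geq2$. So the kernel is $Lx_s$.
\end{proof}

Fix independent linear forms $\ell_0,\ell$ on $V$. The elements $\lambda_s=\ell(x_s)/\ell_0(x_s)$ of $L$ are distinct. Put
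$$\chi(\lambda)=\prod_{s\in B}(\lambda-\lambda_s),\qquad P(\lambda)=\sum_{s\in B}\frac{\chi(\lambda)}{\lambda-\lambda_s}\,x_s.$$
The summands of $x_B$ are recovered from the roots of $\chi$ by
\begin{equation}\label{summand}
x_s=P(\lambda_s)/\chi'(\lambda_s).
\end{equation}

\begin{theorem}\label{formula} The coefficients of $\chi$ and $P$ are the values at $x_B$ of rational functions on $V$, with numerators and a common denominator of degree at most $DN^{O(1)}$.
\end{theorem}

\begin{proof} Call a matrix \emph{small} if its entries have this form, with a denominator that does not vanish at $x_B$. Call a subspace small if it has a small basis. By Cramer's rule, smallness is preserved by a bounded number of sums, products, determinants, inverses, kernels and solutions of linear systems, for matrices of size $N^{O(1)}$.

Choose equations $f_1,\ldots,f_c$ of degree at most $D$ whose differentials at $x_B$ cut out $T_B$. In particular $T_B$ is small. Let $u=\sum u_s$ with $u_s\in T_s$, and apply $\partial\in\mathcal D_s$ to the identity $df_i(x_B)(u)=0$. Since $\partial u_y\in T_y$ for $y\neq s$, we get
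$$d^2f_i(x_B)(\partial x_s,u)=-df_i(x_B)(\partial u_s).$$
By Lemma \ref{second}, the common kernel of the bilinear forms $d^2f_i(x_B)$ on $T_B$ is therefore $\Lambda=\langle x_1,\ldots,x_r\rangle$. So $\Lambda$ is small.

We pass from $\Lambda$ to the summands by simultaneous diagonalization, in the manner of \cite{DL}. Let $Y\subset V\otimes V$ be the span of the tensors $x\otimes x$ with $x\in X$. We claim that the small space $\Sigma=(\Lambda\otimes\Lambda)\cap Y_L$ is spanned by the $x_s\otimes x_s$. Let $e_{ij}$ be the matrix units of $\mathfrak{gl}(V_1)$, and put $\Theta=d_1^{-2}\sum_{i,j} e_{ij}\otimes e_{ji}$. If $x,x'\in X$ have first factors $v_1,v_1'$, then
$$\Theta(x\otimes x')=x[v_1']\otimes x'[v_1].$$
So $\Theta-1$ kills $Y$. The vectors $(\Theta-1)(x_s\otimes x_y)$ lie in the independent spaces $T_s\otimes T_y$, and they are nonzero for $s\neq y$. This proves the claim.

Contraction with $\ell_0$ is an isomorphism $\Sigma\to\Lambda$. Composing its inverse with contraction by $\ell$, we get an endomorphism $\mathcal A$ of $\Lambda$ with $\mathcal Ax_s=\lambda_sx_s$. Its matrix in a small basis is small. Finally,
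$$\chi(\lambda)=\det(\lambda-\mathcal A),\qquad P(\lambda)=\mathrm{adj}(\lambda-\mathcal A)\,x_B. \qedhere$$
\end{proof}

We now substitute this formula into the $2$-minors that define $X$.

\begin{theorem}\label{ideal} There are an ideal $\mathfrak a\subset I(\sigma_r)$ generated in degree at most $DN^{O(1)}$ and a polynomial $\Delta\notin I(\sigma_r)$ of degree at most $DN^{O(1)}$ such that
$$I(\sigma_r)=\mathfrak a:\Delta^\infty.$$
Every tensor at which $\mathfrak a$ vanishes and $\Delta$ does not has rank at most $r$.
\end{theorem}

\begin{proof} By Theorem \ref{formula} we can lift $\chi$ and $P$ to polynomials in $\lambda$ with coefficients in $K[V][1/p]$ and $V\otimes K[V][1/p]$, where $p$ is the common denominator. We keep $\chi$ monic of degree $r$. The coefficient of $\lambda^{r-1}$ in $P$ is $x_B$, and we lift it to the tensor $\xi$ whose entries are the coordinates of $V$.

For each $2$-minor $q$, divide $q(P(\lambda))$ by $\chi(\lambda)$. Let $\mathfrak a$ be generated by the numerators of the coefficients of all the remainders. Let $\Delta$ be $p$ times the numerator of the discriminant of $\chi$. These operations multiply the degrees by $O(r)$. By (\ref{summand}), $\mathfrak a\subset I(\sigma_r)$ and $\Delta\notin I(\sigma_r)$. As $I(\sigma_r)$ is prime, it contains $\mathfrak a:\Delta^\infty$.

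Let $\mathcal O=(K[V]/\mathfrak a)[1/\Delta]$. Let $\mathcal O'\supset\mathcal O$ be a finite free extension over which $\chi=\prod(\lambda-\mu_s)$. The differences of the $\mu_s$ are units, so Lagrange interpolation gives
$$\xi=\sum_{s=1}^r P(\mu_s)/\chi'(\mu_s).$$
All the $2$-minors vanish on each summand. By \cite{Be}, each summand is an $\mathcal O'$-point of the reduced scheme $\overline X$. The addition map $\overline X^{\,r}\to V$ factors through $\sigma_r$, so every element of $I(\sigma_r)$ vanishes in $\mathcal O'$, and hence in $\mathcal O$. This gives the other inclusion. The same identity at a $K$-point proves the last assertion.
\end{proof}

\section{Other homogeneous varieties}\label{other}

Section \ref{systems} and the proofs of Theorems \ref{one} and \ref{explicit} use only the following properties:
\begin{itemize}
\item $V$ is an irreducible module for a reductive group $G$, not necessarily connected, and $X$ is an irreducible orbit stable under scalars;
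\item the conclusion of Lemma \ref{gap} holds for a positive integer $\delta$;
\item $\overline X$ is parameterized by forms of degree $d\geq2$ in $m$ variables.
\end{itemize}
So those two theorems hold whenever these properties do. We record two cases.

\begin{theorem} Let $r\geq1$, and suppose that $c=N-rm\geq16m^2$.
\begin{enumerate}
\item For the Grassmannian of $k$-planes in $K^n$, with $3\leq k\leq n-4$, where $N=\binom nk$ and $m=1+k(n-k)$, the variety $\sigma_r$ is generically defined in degree $Nk^{4N/c}$.
\item For the Segre embedding of $(\PP^1)^t$, with $t\geq4$, where $N=2^t$ and $m=t+1$, the variety $\sigma_r$ is generically defined in degree $Nt^{4N/c}$.
\end{enumerate}
\end{theorem}

\begin{proof} 1. Take $G=GL_n$, and write $K^n=U\oplus W$ with $x\in\bigwedge^kU$. The summands $\bigwedge^{k-a}U\otimes\bigwedge^aW$ of $V$ are pairwise non-isomorphic irreducible modules for $SL(U)\times GL(W)$, and the maps $W\to U$ lower $a$ by one. As in Lemma \ref{gap}, we can take $\delta=\binom k2\binom{n-k}2\geq m$. The cone is parameterized by the maximal minors of $(zI_k\mid A)$, where $A$ is a $k\times(n-k)$ matrix, so $d=k$.

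2. Take $G=GL_2^t\rtimes\mathfrak S_t$. The stabilizer of $v^{\otimes t}$ permutes transitively the lines $V_\alpha$ with $|\alpha|=2$. So we can take $\delta=\binom t2\geq m$, and $d=t$.

In both cases $\eta=1$, and Theorem \ref{explicit} applies.
\end{proof}

\end{document}
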